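\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\Oh}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\m}{\mathfrak m}
\newcommand{\rel}{\mathrm{rel}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\ks}{ks}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
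\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newcommand{\sub}[1]{\par\medskip\refstepcounter{thm}\noindent\textbf{\thethm.\ #1}\ }

\title{Smoothing cones over arbitrary K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all polarised K3 surfaces $(S,L)$ whose affine cone is smoothable. They are those for which $\Pic S$ primitively contains the Picard lattice of a smooth Fano 3-fold, with $L$ as anticanonical class. In particular, the affine and the projective cone are smoothable together, and neither is smoothable in genus $30$, $31$ or above $33$. The main step is a local-to-global smoothing theorem for Gorenstein Fano 3-folds with isolated canonical singularities, which need not be complete intersections.
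\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\sub{}
In this paper, we decide for every polarised K3 surface whether the cone over it can be smoothed. The definitions are recalled in \ref{basic}.

For an elliptic curve the answer depends only on the degree, which must be at most $9$ \cite{Pinkham}. For K3 surfaces it depends on the surface as well. Projective cones over general K3 surfaces were treated by Ciliberto, Lopez and Miranda \cite{CLM,CLM2}. Coughlan and Sano \cite{CS} showed that, for a \emph{general} K3 surface with a \emph{primitive} polarisation of genus $g$, the affine cone is smoothable precisely for $g\le10$ and $g=12$. Their obstruction is the vanishing of $T^1$ in nonzero degrees. In the remaining genera this vanishing is now known for all surfaces of Picard rank one, and for many others \cite{CDS,Totaro}. However, it fails for certain K3 surfaces of arbitrarily large genus \cite{Totaro}.

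Our main result makes no assumption on the surface or the polarisation. For a smooth Fano 3-fold $V$, we regard $\Pic V$ as a lattice with the form $(D,D')\mapsto D\cdot D'\cdot(-K_V)$.

\begin{thm}\label{main}
Let $S$ be a smooth K3 surface and $L$ an ample line bundle on $S$. The following are equivalent:
\begin{itemize}
\item[\rm(i)] the affine cone $C_a(S,L)$ is smoothable;
\item[\rm(ii)] the projective cone $C_p(S,L)$ is smoothable;
\item[\rm(iii)] there are a smooth Fano 3-fold $V$ and a primitive embedding of lattices $\Pic V\hookrightarrow\Pic S$ which sends $-K_V$ to $L$.
\end{itemize}
\end{thm}

The equivalence of (i) and (ii) answers the question raised in \cite[\S1]{CS}. Define the genus by $L^2=2g-2$, whether or not $L$ is primitive. The next statement confirms the expectation in \cite[\S4]{CS} that no cone of genus $>33$ is smoothable.

\begin{cor}\label{genus}
There is a polarised K3 surface of genus $g$ with smoothable affine cone if and only if $2\le g\le29$ or $g\in\{32,33\}$.
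\end{cor}

\sub{}
We prove Theorem \ref{main} in Section \ref{sec:proof} and draw consequences in Section \ref{sec:special}. The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) come from a theorem of Beauville \cite{Beauville} and sweeping out the cone, as in \cite{CS}. The difficulty in the converse is that a smoothing of the affine cone may involve deformations of positive degree, which do not extend to the projective cone. For surfaces of general type, (i) does not imply (ii) \cite[\S2]{CS}.

In Section \ref{sec:cones} we rescale a given smoothing and obtain a Fano 3-fold containing $S$, whose singularities are canonical and smoothable. We then apply the following result, proved in Sections \ref{sec:local} and \ref{sec:global}.

\begin{thm}\label{fano}
Let $W$ be a Fano 3-fold with Gorenstein canonical singularities, such that $|{-K_W}|$ contains a smooth surface. Then $W$ has a projective smoothing if and only if each of its singular points is smoothable.
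\end{thm}

The singularities here are isolated, since $W$ is smooth along an ample divisor.

\sub{}
Smoothability of Fano 3-folds was proved by Namikawa \cite{Namikawa} for Gorenstein terminal singularities, by Friedman and Laza \cite{FL} for isolated rational hypersurface singularities, and by Tenie \cite{Tenie} for isolated Du Bois complete intersection singularities. See \cite{Gross,Imagi} for related results and \cite{CHP} for the toric case. In Theorem \ref{fano} the embedding dimension is unrestricted and deformations may be obstructed.

The use of the sheaf $\Omega^2(\log E)(-E)$ on a resolution is due to Namikawa and Steenbrink \cite{NS}. We combine it with a dimension count on smoothing components, in the spirit of \cite{GL}, and with a weighted normal form for the singularities. Our treatment of weights on the cone follows Pinkham \cite{Pinkham}.

\sub{}
The ground field is $\C$, except in Sections \ref{sec:local} and \ref{sec:global}, where we also use algebraically closed extensions $k$ of $\C$.

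\section{Affine cones and Fano 3-folds}\label{sec:cones}

\sub{Cones and smoothings.}\label{basic}
For a polarised K3 surface $(S,L)$, put
\[
R(S,L)=\bigoplus_{m\ge0}H^0(S,L^{\otimes m}),\qquad C_a(S,L)=\Spec R(S,L),\qquad C_p(S,L)=\Proj R(S,L)[x],
\]
with $\deg x=1$. The ring $R(S,L)$ is Gorenstein, and its canonical module is generated in degree $0$ \cite{GW}. A scheme is \emph{smoothable} if it is a fibre of a flat family, over an integral base of finite type, whose general fibre is smooth.

We use the following standard facts \cite{Artin,Elkik}. An isolated singularity has an algebraic miniversal deformation, which is versal at nearby points. A component of its base is a \emph{smoothing component} if the general fibre over it is smooth, and the singularity is \emph{smoothable} if such a component exists. This depends only on the completed local ring, and is unaffected by an extension of algebraically closed fields. It is equivalent to the existence of a flat deformation $k[[z,t]]/(f_j)$ over $k[[t]]$ such that
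\begin{equation}\label{jac}
\text{a power of $t$ lies in the ideal generated by the $f_j$ and the $c\times c$ minors of $(\partial f_j/\partial z_l)$,}
\end{equation}
where $c$ is the codimension. The singularities of any geometric fibre over a smoothing component are again smoothable.

\sub{Extensions.}\label{ext}
An \emph{extension} of $(S,L)$ is a non-negatively graded ring $\cA$ with a nonzerodivisor $x$ of degree $1$ and an identification $\cA/(x)=R(S,L)$. It is \emph{trivial} if it is isomorphic to $R(S,L)[x]$, compatibly with these data.

Put $W=\Proj\cA$. The $\C^*$-action on $\Spec\cA$ is free outside the vertex, both where $x=0$ and where $x\ne0$. Hence $\Oh_W(1)$ is an ample line bundle, and $S=\{x=0\}$ is a Cartier divisor with $\Oh_W(1)|_S=L$. The ring $\cA$ is Gorenstein and $\omega_W=\Oh_W(-1)$. Since $W$ is smooth along $S$, it is a normal Gorenstein Fano 3-fold with isolated singularities.

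The next lemma also follows from a theorem of Ishii \cite{Ishii}. We give a short proof, using the vector field method of \cite{Wahl}.

\begin{lem}\label{canonical}
If $\cA$ is a nontrivial extension, then $W$ has canonical singularities.
\end{lem}

\begin{proof}
Suppose not, and let $\pi\colon Y\to W$ be a resolution which is an isomorphism near $S$. Then $\pi_*\omega_Y(S)$ is a proper ideal sheaf in $\omega_W(S)\cong\Oh_W$, so it has no sections. Thus $H^0(S,\omega_S)\to H^1(Y,\omega_Y)$ is injective. By Serre duality and Hodge symmetry, some holomorphic 2-form on $Y$ has nonzero restriction to $S$.

Write this form as the contraction of a generator of $\omega_W(S)$ with a vector field $\theta$ on the smooth locus of $W$. Then $\theta$ vanishes along $S$. If $s$ is a local equation of $S$, then $\theta(s)/s$ restricts to a constant $c\ne0$ on $S$, namely the ratio of two nonzero 2-forms on $S$.

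Consequently $\theta$ is a derivation of $\Oh(W\setminus S)$ which preserves $\Phi_m=H^0(W,\Oh_W(mS))$, and acts on $\Phi_m/\Phi_{m-1}=H^0(S,L^{\otimes m})$ as $-cm$. Its eigenspaces give a grading of $\Oh(W\setminus S)$ which splits the filtration. So $\cA=\bigoplus_m\Phi_m$ is trivial.
\end{proof}

\sub{Rescaling a smoothing.}
We now pass from a smoothing of arbitrary weights to an extension.

\begin{prop}\label{rescale}
If $C_a(S,L)$ is smoothable, then $(S,L)$ has a nontrivial extension for which every singular point of $W$ is smoothable.
\end{prop}

\begin{proof}
Write $R(S,L)=\C[z_1,\dots,z_N]/(f_j)$, with $z_l$ of degree $w_l\ge1$ and $f_j$ homogeneous of degree $b_j$. By \cite[Proposition 2.3]{Pinkham}, the formal miniversal deformation can be chosen $\C^*$-equivariant. Thus its base has coordinates $s_i$ of weights $e_i\in\ZZ$ and is defined by homogeneous power series. The family is defined by series $F_j(z,s)$ which are homogeneous of weight $b_j$, and homogeneous relations among the $f_j$ lift to homogeneous relations among the $F_j$. Choose an arc $s(t)$ in the base, with $s(0)=0$, such that the $F_j(z,s(t))$ satisfy \eqref{jac}.

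We claim that $s_i(t)\ne0$ for some $i$ with $e_i>0$. Otherwise $F_j(z,s(t))$ has weighted order $b_j$ in $z$. The leading parts of the lifted relations show that the leading forms define a flat graded deformation of $R(S,L)$ over $\C[[t]]$. Those leading parts generate all relations among the leading forms, so all such relations lift. Hence the weight filtration on
\[
R'=\C((t))[[z]]/(F_j(z,s(t)))
\]
has the same Hilbert function as $R(S,L)$. Its $m$-th step contains the $m$-th power of the maximal ideal, and has colength asymptotic to $L^2m^3/6$. But $R'$ has embedding dimension at most $3$ by \eqref{jac}. This contradicts $L^2\ge2$.

Let $\nu/\mu>0$ be the maximum of the numbers $e_i/\operatorname{ord}_t s_i(t)$, with $\mu,\nu$ positive integers, and put
\[
s_i'(\lambda)=\lambda^{-\mu e_i}s_i(\lambda^\nu)\in\C[[\lambda]],\qquad \beta_i=s_i'(0).
\]
Then $\beta\ne0$, and $\beta_i=0$ whenever $e_i\le0$. In a homogeneous series in $(z,s)$, a bound on the exponents of the variables of weight $\le0$ bounds all exponents. So the substitution $s=s'(\lambda)$ in such a series converges in $\C[z][[\lambda]]$. By homogeneity, $s'(\lambda)$ satisfies the equations of the base, and so does $(\beta_ix^{e_i})_i$. Since relations lift,
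\[
\cA=\C[z,x]\big/\big(F_j(z,(\beta_ix^{e_i})_i)\big)
\]
is an extension of $(S,L)$. For the same reason, the $F_j(z,s'(\lambda))$ define a flat formal deformation of $W\setminus S=\{F_j(z,\beta)=0\}$.

We have $F_j(\lambda^{\mu w}z,s(\lambda^\nu))=\lambda^{\mu b_j}F_j(z,s'(\lambda))$. Substitute $z_l\mapsto\lambda^{\mu w_l}z_l$ and $t\mapsto\lambda^\nu$ in \eqref{jac}. We find that a power of $\lambda$ lies in the ideal generated by the $F_j(z,s'(\lambda))$ and their Jacobian minors. Hence every singular point of $W$ is smoothable.

It remains to see that $\cA$ is nontrivial. Let $m$ be the least $e_i$ with $\beta_i\ne0$. Modulo $x^{m+1}$, the ring $\cA$ is the pull-back of a nonzero first order deformation under $\epsilon\mapsto x^m$. A trivialisation of $\cA$ would reduce modulo $x^m$ to an automorphism of the trivial deformation. This automorphism is the exponential of a derivation, so it lifts. We could therefore trivialise $\cA/(x^{m+1})$ by a map which is the identity modulo $x^m$. The first order deformation would then be zero, a contradiction.
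\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

In this section we deduce Theorem \ref{main} from Theorem \ref{fano}.

\sub{(i) implies (iii).}
Take $W$ as in Proposition \ref{rescale}. By Lemma \ref{canonical} and Theorem \ref{fano}, it is the central fibre of a projective family over a disc whose other fibres $W_t$ are smooth Fano 3-folds. Since $H^1(W,-K_W)=0$, after shrinking the disc $S$ extends to a smooth family of surfaces $S_t\in|{-K_{W_t}}|$. We use this family to identify $H^2(S_t,\ZZ)$ with $H^2(S,\ZZ)$.

For $t\ne0$, the Lefschetz theorem shows that $\Pic W_t=H^2(W_t,\ZZ)\to H^2(S,\ZZ)$ is a primitive embedding of lattices. It sends $-K_{W_t}$ to $L$. Its image does not depend on $t$, and is of type $(1,1)$ on $S_t$ for all $t\ne0$. By continuity of the periods, the image lies in $\Pic S$.

\sub{(iii) implies (ii), and (ii) implies (i).}\label{beauville}
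Fix a smooth Fano 3-fold $V$. Let $\mathcal K_V$ be the moduli stack of K3 surfaces with a primitive embedding of $\Pic V$ in their Picard lattice, sending $-K_V$ to an ample class. Beauville \cite[Theorem and Proposition 2.6]{Beauville} proves that $\mathcal K_V$ is irreducible of dimension $20-b_2(V)$. He also proves that its general member $(S',L')$ is an anticanonical divisor in a smooth Fano 3-fold $V'$, with $L'=-K_{V'}|_{S'}$.

Let $s$ be the section defining $S'$, and let $R(V')$ be the anticanonical ring. The family $\Proj R(V')[x]/(s-\lambda x)$ has fibre $V'$ for $\lambda\ne0$ and $C_p(S',L')$ for $\lambda=0$. Now join $(S,L)$ to general members of $\mathcal K_V$ by an irreducible curve. The projective cones form a flat family over this curve, which we embed using $\Oh(m)$ for $m\gg0$. In the Hilbert scheme, the general cone lies in the closure of the locus of smooth subschemes. Hence so does $C_p(S,L)$, which proves (ii).

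Finally, given a smoothing of $C_p(S,L)$, remove from its total space the divisor $\{x=0\}$ of the central fibre. The result is a smoothing of $C_a(S,L)$. \qed

\section{Cones over particular K3 surfaces}\label{sec:special}

\sub{The possible genera.}
By the classification of Iskovskikh and Mori--Mukai \cite{IP,MM}, the degrees $(-K_V)^3$ of smooth Fano 3-folds are $2,4,\dots,56$, $62$ and $64$. Each such $V$ has a smooth anticanonical divisor \cite{IP}, and this divisor satisfies (iii). This proves Corollary \ref{genus}.

More precisely, in the moduli space of genus $g$, the surfaces with smoothable cone form the union of the images of the finitely many $\mathcal K_V$ with $(-K_V)^3=2g-2$.

\sub{Picard rank one.}
If $\Pic S$ has rank one, then (iii) says that $(\Pic S,L)\cong(\Pic V,-K_V)$. The list of Fano 3-folds with $b_2=1$ gives the following.

\begin{cor}
Suppose that $\Pic S=\ZZ H$, with $H$ ample of genus $h$. Then $C_a(S,H^{\otimes n})$ is smoothable exactly in the following cases: $n=1$ and $h\le10$ or $h=12$; $n=2$ and $h\le6$; $(h,n)=(4,3)$; $(h,n)=(3,4)$.
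\end{cor}

\begin{rem}
The list in \cite[\S4]{CS} also contains $(h,n)=(3,3)$. The 3-fold $W_4\subset\PP(1,1,1,1,3)$ used there has a rigid point of type $\frac13(1,1,1)$ away from $S$. Sweeping out the cone therefore gives only a partial smoothing, and by the corollary no full smoothing exists.
\end{rem}

\begin{eg}
Condition (iii) is weaker than asking that $S$ itself lie in a smooth Fano 3-fold (compare \cite[Conjecture 1.1]{Coughlan}). Let $S$ be an elliptic K3 surface with irreducible fibres, fibre class $E$ and a section $\Gamma$. Then $L=12E+\Gamma$ is a primitive polarisation of genus $12$, so its cone is smoothable. However, $\Gamma$ is a base curve of $|L|$, whereas a smooth Fano 3-fold of degree $22$ has free anticanonical system \cite{IP}.
\end{eg}

\section{On smoothings of canonical singularities}\label{sec:local}

This section contains the local part of the proof of Theorem \ref{fano}.

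\sub{Two tools.}
The first is the logarithmic Akizuki--Nakano theorem for $\Q$-divisors \cite[\S2.1]{AMPW}. Let $\pi$ be a projective morphism from a smooth variety $Y$ to a variety, and let $\Delta$ be a simple normal crossing divisor on $Y$. If $M$ is a $\pi$-ample $\Q$-divisor whose fractional part is supported on $\Delta$, then
\begin{equation}\label{AN}
R^j\pi_*\big(\Omega^i_Y(\log\Delta)(\lceil M\rceil-\Delta)\big)=0\qquad\text{for }i+j>\dim Y.
\end{equation}

The second concerns traces. For a divisorial valuation $v=c\operatorname{ord}_E$, with $c>0$, and a rational form $\eta$ of top degree, put $a_v(\eta)=c(1+\operatorname{ord}_E\eta)$. This number does not change when $\eta$ is pulled back to a finite extension and $v$ is extended.

Let $P=k[[u_1,\dots,u_m]]\subset R$ be a finite extension, with $R$ a normal Gorenstein local ring. A generator $\eta$ of $\omega_R$ corresponds to a generator $\sigma$ of $\Hom_P(R,P)$ through $\Tr(r\eta)=\sigma(r)\,du$, where $du=du_1\wedge\dots\wedge du_m$. Let $v_0$ be a monomial valuation on $P$ with positive rational weights. Then for $r\in R$,
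\begin{equation}\label{trace}
v_0(\sigma(r))+\sum_iv_0(u_i)\ \ge\ \min_{v\mid v_0}a_v(r\eta),
\end{equation}
where $v$ runs over the extensions of $v_0$. Indeed, write $r\eta=h\,du$. Then $a_v(r\eta)=v(h)+\sum v_0(u_i)$, while $\sigma(r)=\Tr h$ and $v_0(\Tr h)\ge\min_v v(h)$.

\sub{The local statement.}\label{setup}
Let $(X,p)$ be an isolated Gorenstein canonical 3-fold singularity over $k$, not smooth. Let $\cX$ be a smoothing of it over a smooth algebraic curve with local parameter $t$. Write
\[
R=\widehat\Oh_{\cX,p}=k[[z_1,\dots,z_N,t]]/I,\qquad I=(f_j).
\]
We pull back resolutions of $\cX$, and sheaves on them, to $\Spec R$. By flat base change, \eqref{AN} still applies.

The first order deformations of $R$ over $k[[t]]$ form the module
\[
\TT=\coker\big(R^N\to\Hom(I,R)\big),
\]
where the map is given by the $\partial/\partial z_l$. We represent a homomorphism by its values $(g_j)$ on the $f_j$. Let $\cU$ and $U$ be the punctured spectra of $R$ and $R/(t)$. Both rings have depth at least $3$, so by \cite{Schl}
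\[
\TT=H^1(\cU,\T_{\cU/k[[t]]}),\qquad T^1_X=H^1(U,\T_U).
\]
The long exact sequence for multiplication by $t$ identifies $\TT/t\TT$ with a subspace $T\subset T^1_X$.

Every derivation of $k[[z,t]]$ defines an element of $\TT$. The derivation $\partial/\partial t$ gives the Kodaira--Spencer class $\kappa$. A derivation $\partial$ of the field $k$, acting on coefficients, gives an element whose image in $T$ we call $\ks(\partial)$. This is the class of the deformation obtained from $X$ by the base change $k\to k[\epsilon]$, $a\mapsto a+\epsilon\,\partial a$. In particular $\ks(\partial)$ does not depend on the coordinates.

Let $Y\to X$ be a log resolution, obtained by blowing up an $\m_p$-primary ideal. Let $E$ be its reduced exceptional divisor, and suppose that $\m_p\Oh_Y=\Oh_Y(-Z)$ is invertible. A generator $\Omega$ of the relative dualising sheaf of $\cX$ identifies relative 2-forms with relative vector fields. For an exceptional divisor $Z'$, put
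\[
K(Z')=\operatorname{im}\big(H^1(Y,\Omega^2_Y(\log E)(-Z'))\to H^1(U,\Omega^2_U)=T^1_X\big).
\]
This is an $\Oh_X$-submodule, so it does not depend on $\Omega$.

\begin{prop}\label{local}
There are such a resolution $Y$ and a subspace $T'\subsetneq T$ for which
\begin{itemize}
\item[\rm(a)] $K(E)\subset T$;
\item[\rm(b)] $K(Z)\subset T'$;
\item[\rm(c)] $\ks(\partial)\in T'$ for every derivation $\partial$ of $k$.
\end{itemize}
\end{prop}

The proof occupies the rest of this section.

\sub{Lifting with weights.}
Suppose we are given rational weights $w_l\ge1$ for the $z_l$ and $\delta>0$ for $t$, such that every monomial in every $f_j$ has weight at least $b>0$. For a sufficiently divisible $e$, let $\mathfrak a$ be the $\m_p$-primary ideal generated by the $z_l^{e/w_l}$ and $t^{e/\delta}$.

Choose a resolution $\pi\colon\cY\to\cX$, by blowing up centres over $p$, with the following properties. The ideals $\m_p\Oh_\cY$ and $\mathfrak a\Oh_\cY$ are invertible, and $\Delta=Y+D$ has simple normal crossings, where $Y$ is the strict transform of $X$ and $D=\pi^{-1}(p)_{\rm red}$. Then $Y\to X$ is a resolution as in \ref{setup}, with $E=D|_Y$.

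Define a $\Q$-divisor $G$ by $\mathfrak a\Oh_\cY=\Oh_\cY(-eG)$. Its support is $D$, the divisor $-G$ is $\pi$-nef, and
\[
v(G)=\min\{v(z_1)/w_1,\dots,v(z_N)/w_N,\ v(t)/\delta\}
\]
for every valuation $v$ centred at $p$. Since $w_l\ge1$, we have $\lceil G\rceil|_Y\le Z$.

Put $\Omega^1_\rel=\Omega^1_\cY(\log\Delta)/\Oh_\cY\frac{dt}t$ and $\Omega^i_\rel=\bigwedge^i\Omega^1_\rel$. These sheaves are locally free, and $\Omega^i_\rel|_Y=\Omega^i_Y(\log E)$. Multiplication by $dt/t$ gives an isomorphism $\Omega^3_\rel\cong\Omega^4_\cY(\log\Delta)$ and an exact sequence
\begin{equation}\label{koszul}
0\to\Omega^2_\rel\to\Omega^3_\cY(\log\Delta)\to\Omega^4_\cY(\log\Delta)\to0.
\end{equation}

\begin{lem}\label{lift}
We have $K(E)\subset T$. Moreover, every element of $K(Z)$ lifts to an element of $\TT$ with a representative $(g_j)$ such that
\[
g_j\Omega\in H^0\big(\cY,\Omega^3_\rel(-\lceil(b+1)G\rceil)\big)\quad\text{for all }j.
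\]
\end{lem}

\begin{proof}
Choose an effective divisor $B$, supported on $D$, with $-B$ $\pi$-ample. For rational $c>0$ and $0<\epsilon''\ll\epsilon'\ll\epsilon\ll1$, both $M=-(c-\epsilon)G-\epsilon'B$ and $M+\epsilon''Y$ are $\pi$-ample, and $\lceil M\rceil=D-\lceil cG\rceil$. By \eqref{AN},
\begin{equation}\label{van}
H^j\big(\Omega^i_\cY(\log\Delta)(-\lceil cG\rceil-Y)\big)=H^j\big(\Omega^i_\cY(\log\Delta)(-\lceil cG\rceil)\big)=0\quad\text{for }i+j>4.
\end{equation}
Together with \eqref{koszul}, this gives $H^2(\Omega^2_\rel(-\lceil cG\rceil-Y))=0$. Hence the restriction
\[
H^1\big(\cY,\Omega^2_\rel(-\lceil cG\rceil)\big)\to H^1\big(Y,\Omega^2_Y(\log E)(-\lceil cG\rceil|_Y)\big)
\]
is surjective. For small $c$ we have $\lceil cG\rceil=D$, and we obtain $K(E)\subset T$.

Now take $c=1$. An element of $K(Z)$ lifts to a \v Cech cocycle $(\gamma_{\alpha\beta})$ with values in $\Omega^2_\rel(-\lceil G\rceil)$, on an affine cover of $\cY$. The cocycle $dz_l\wedge\gamma_{\alpha\beta}$ takes values in $\Omega^3_\rel(-\lceil(w_l+1)G\rceil)$, which has no $H^1$ by \eqref{van}. So $dz_l\wedge\gamma_{\alpha\beta}=\tau^l_\beta-\tau^l_\alpha$ for local sections $\tau^l_\alpha$ of that sheaf.

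Since $\sum_l(\partial f_j/\partial z_l)\,dz_l=0$ in $\Omega^1_\rel$, the forms $\sum_l(\partial f_j/\partial z_l)\,\tau^l_\alpha$ glue to a global form $g_j\Omega$. It has the stated vanishing, because $\partial f_j/\partial z_l$ has weight at least $b-w_l$. On $\cU$, this construction inverts the connecting homomorphism $\Hom(I,R)\to H^1(\cU,\T_{\cU/k[[t]]})$ of the normal bundle sequence. Thus, up to sign, $(g_j)$ represents the class of $\gamma$.
\end{proof}

This proves (a) for any choice of weights. For (b) and (c) we distinguish two cases.

\sub{Complete intersections.}
Suppose that $X$ is a complete intersection. Choose the presentation so that the $f_j(z,0)$ form a regular sequence in $(z)^2$. Every tuple $(g_j)$ defines an element of $\TT$, so $T=T^1_X\ne0$. Put $T'=\m_pT^1_X$. It is a proper subspace, and (c) is clear.

Apply Lemma \ref{lift} with $w_l=1$ and $\delta=b=2$, so that $G|_Y=Z$. An element of $K(Z)$ is represented by functions $g_j$ on $X$ with $g_j\Omega\in H^0(\Omega^3_Y(\log E)(-3Z))$. If some $g_j$ were a unit, then $a_v(\Omega)\ge3v(\m_p)$ for every divisorial valuation $v$ of $X$ centred at $p$.

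To exclude this, let $u_1,u_2,u_3$ be a system of parameters generating a reduction of $\m_p$, and let $v_0$ be the order function of $k[[u]]$. All its extensions have $v(\m_p)=1$. Since $X$ is singular, the socle of $\Oh_{X,p}/(u)$ is generated by some $r\in\m_p$, and $\sigma(r)$ is a unit. By \eqref{trace}, some extension has $a_v(\Omega)\le3-v(r)\le2$. Hence all $g_j$ lie in $\m_p$, which proves (b).

\sub{A normal form in the remaining case.}\label{normalform}
From now on $X$ is not a complete intersection. Since it is Gorenstein, its embedding dimension is $n+3$ with $n\ge3$. By theorems of Reid and Laufer \cite{Reid}, \cite[4.57, 5.30]{KM}, a general hyperplane section through $p$ is a Gorenstein elliptic singularity whose multiplicity equals its embedding dimension. So $X$ has multiplicity $n+2$.

For general $x_1,x_2,x_3\in\m_R$, the ring $R$ is therefore free of rank $n+2$ over $P=k[[x_1,x_2,x_3,t]]$, and $R/\m_PR$ is Gorenstein with Hilbert function $(1,n,1)$. Lift a minimal set of generators of its maximal ideal to $y_1,\dots,y_n\in R$. The products $y_iy_j$ define a nondegenerate quadratic form with values in the free rank one module $R/(P+\sum Py_l)$. After a $P$-linear change of the $y_i$, its matrix is the identity. Then $1,y_1,\dots,y_n,\zeta=y_1^2$ is a basis of $R$ over $P$, and $R$ is the quotient of $P[[y]]$ by
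\[
f_{ij}=q_{ij}(y)-\sum_la_{ij}^ly_l-c_{ij},\qquad a_{ij}^l,\,c_{ij}\in\m_P.
\]
Here $q_{ij}=y_iy_j$ for $i\ne j$, $q_{ii}=y_i^2-y_1^2$, and $f_{11}=0$. These equations suffice, because the quotient by them is generated over $P$ by the same $n+2$ elements.

Regard $a=(a^l_{ij})$ as a tuple of linear forms in $y$. Translating $y$ by $\beta\in\m_P^{\oplus n}$ changes $a$ by $\pm\tau(\beta)$, where $\tau(\beta)=(\sum_l\beta_l\,\partial q_{ij}/\partial y_l)_{ij}$. Fix a $k$-linear complement $\Pi$ to $\tau(k^n)$ in the space of such tuples. After a translation, we may assume that
\begin{equation}\label{Pi}
a\in\Pi\otimes_kP.
\end{equation}

Let $J\subset P$ be the ideal generated by the $a^l_{ij}$. For distinct $i,j,l$, compare the coefficients of $y_l$ in the identities
\[
(y_iy_j)y_l=(y_iy_l)y_j,\qquad (y_i^2-y_j^2)y_l=(y_iy_l)y_i-(y_jy_l)y_j.
\]
We obtain $c_{ij}\in J^2$ and $c_{ii}-c_{jj}\in J^2$. As $n\ge3$ and $c_{11}=0$, all the $c_{ij}$ lie in $J^2$. The $f_{ij}$ and all their first derivatives therefore vanish on $V(J)\cap\{y=0\}$. Since $\cX$ is smooth away from $p$, the ideal $J$ is $\m_P$-primary.

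Suppose that $v_0$ is a monomial valuation on $P$ with $v_0(J)\ge d>0$, and give each $y_i$ weight $d$. Then the $f_{ij}$ have weight at least $2d$. Let $R_{\ge m}$ be the image in $R$ of the series of weight at least $m$. Reduction modulo the $f_{ij}$ lowers the degree in $y$ without lowering the weight, so
\begin{equation}\label{filt}
R_{\ge m}=P_{\ge m}\oplus\bigoplus_lP_{\ge m-d}\,y_l\oplus P_{\ge m-2d}\,\zeta.
\end{equation}
It follows that the $i$-th coefficient of the characteristic polynomial of $y_l$ lies in $P_{\ge id}$. Hence
\begin{equation}\label{vy}
v(y_l)\ge d,\quad v(\zeta)\ge2d\qquad\text{for every extension $v$ of $v_0$.}
\end{equation}
The same statements hold for $P/(t)\subset R/(t)$.

Let $\sigma\colon R\to P$ be the coefficient of $\zeta$. It is nonzero on the socle of $R/\m_PR$, so it generates $\Hom_P(R,P)$. We choose $\Omega$ so that $\Omega\wedge dt$ corresponds to $\sigma$.

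\sub{The choice of weights.}
We claim that the linear parts of the elements of $J$ span a space of dimension at least $2$ modulo $t$. Otherwise, after a linear change of coordinates, $J$ has weight at least $2$ in $k[[x_1,x_2,x_3]]$ for the weights $(2,1,1)$. Apply \eqref{trace} on $X$ with $r=\zeta$, and \eqref{vy} with $d=2$. We get a valuation with $a_v(\Omega)\le4-v(\zeta)\le0$. This is impossible, since $X$ is canonical.

We may thus change coordinates in $P$, over $k[[t]]$, so that $x_1,x_2\in J$. Write $x=x_3$ and $J'=J\cap k[[x,t]]$, so that $J=(x_1,x_2)+J'P$. Modulo $t$, the ideal $J'$ is $(x^d)$ for some $d\ge1$. By Weierstrass preparation and a substitution $x\mapsto x+\varphi(t)$, we may assume that $J'$ contains a polynomial
\[
h=x^d+h_2(t)x^{d-2}+\dots+h_d(t)
\]
with no term in $x^{d-1}$.

Let $\delta$ be the maximum of $(d-i)/j$ over the monomials $x^it^j$ with $i<d$ which occur in elements of $J'$. Such monomials have $j\ge1$, and they exist because $J'$ contains a power of $t$. Thus $\delta>0$ and the maximum is attained. We assign the weights
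\[
\operatorname{wt}x_1=\operatorname{wt}x_2=\operatorname{wt}y_l=d,\qquad\operatorname{wt}x=1,\qquad\operatorname{wt}t=\delta,
\]
and let $v_0$ be the resulting valuation on $P$. Then $v_0(J)\ge d$, and
\begin{equation}\label{edge}
\text{the weight $d$ part of some element of $J'$ is not a multiple of $x^d$.}
\end{equation}

\sub{End of the proof of Proposition \ref{local}.}
Let $\TT'\subset\TT$ be the submodule of classes which have a representative $(g_{ij})$ with all $g_{ij}\in R_{\ge2d}$. Let $T'$ be its image in $T$. Differentiating coefficients does not lower weights, so (c) holds.

For (b), apply Lemma \ref{lift} with $b=2d$, and let $g$ be one of the functions it provides. Every extension $v$ of $v_0$ has $v(G)=1$ by \eqref{vy}. Since $(\cY,\Delta)$ is log canonical, it follows that
\[
a_v(g\,\Omega\wedge dt)\ge2d+1+\delta.
\]
The right hand side is the sum of the weights of $x_1,x_2,x,t$. So \eqref{trace} and \eqref{vy} give $\sigma(gy_l)\in P_{\ge d}$ and $\sigma(g\zeta)\in P_{\ge2d}$. Write $g=g_0+\sum g_ly_l+g_\zeta\zeta$, with coefficients in $P$. Then
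\[
\sigma(gy_l)=g_l+g_\zeta\,\sigma(\zeta y_l),\qquad
\sigma(g\zeta)=g_0+\sum_lg_l\,\sigma(\zeta y_l)+g_\zeta\,\sigma(\zeta^2).
\]
By \eqref{filt}, $\sigma(\zeta y_l)\in P_{\ge d}$ and $\sigma(\zeta^2)\in P_{\ge2d}$. Hence $g_l\in P_{\ge d}$ and $g_0\in P_{\ge2d}$. Thus $g\in R_{\ge2d}$, which proves (b).

It remains to show that $T'\ne T$. By Nakayama's lemma, it suffices to prove that $\kappa\notin\TT'$. Suppose the contrary. Then there are $\theta_m,\beta_l\in R$ such that
\[
\Big(\frac\partial{\partial t}+\sum_m\theta_m\frac\partial{\partial x_m}+\sum_l\beta_l\frac\partial{\partial y_l}\Big)f_{ij}\in R_{\ge2d}\qquad\text{for all }i,j.
\]
The derivatives of $f_{ij}$ with respect to $x_m$ and $y_l$ lie in $R_{\ge d}$, and $R=P+R_{\ge d}$. So we may take $\theta_m,\beta_l\in P$.

Let $\xi$ be the derivation $\partial/\partial t+\sum\theta_m\,\partial/\partial x_m$ of $P$. By \eqref{filt}, the coefficients of the $y_l$ show that $\tau(\beta)-\xi(a)$ has entries in $P_{\ge d}$. Projecting to $\Pi$ and using \eqref{Pi}, we see that $\xi(a)$ has entries in $P_{\ge d}$. Therefore $\xi(J)\subset P_{\ge d}$. Setting $x_1=x_2=0$, we obtain a derivation
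\[
\xi'=\frac\partial{\partial t}+\theta(x,t)\frac\partial{\partial x}
\]
of $k[[x,t]]$ which maps $J'$ to series of weight at least $d$.

Let $\xi_0$ be the homogeneous part of $\xi'$ of lowest weight. Its weight is at most $-\delta<0$, so $\xi_0$ kills the weight $d$ part of every element of $J'$. Since $\partial/\partial x$ does not kill the weight $d$ part of $h$, we must have $\xi_0=\partial/\partial t+\theta_0\,\partial/\partial x$. Here $\theta_0$ is homogeneous of weight $1-\delta<1$, so it depends only on $t$.

The kernel of $\xi_0$ on $k[x,t]$ is $k[x-\psi(t)]$, where $\psi'=\theta_0$ and $\psi(0)=0$. Hence the weight $d$ part of every element of $J'$ is a multiple of $(x-\psi)^d$. As $h$ has no term in $x^{d-1}$, we get $\psi=0$. This contradicts \eqref{edge}. \qed

\section{On Fano 3-folds with isolated canonical singularities}\label{sec:global}

\sub{Local-to-global obstructions.}
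Let $W$ be as in Theorem \ref{fano}, but defined over $k$. Put $A=-K_W$ and let $S\in|A|$ be smooth. By Kawamata--Viehweg vanishing, $H^i(W,mA)=0$ for $i>0$ and $m\ge0$, and so $S$ is a K3 surface.

Let $j\colon W^\circ\to W$ be the inclusion of the smooth locus. The first order deformations of $W$ form the space $H^1(W^\circ,\T_{W^\circ})$ \cite{Schl}. The Leray spectral sequence for $j$ gives an exact sequence
\begin{equation}\label{lg}
H^1(W^\circ,\T_{W^\circ})\longrightarrow\bigoplus_qT^1_{W,q}\xrightarrow{\ \ob\ }H^2(W,\T_W),
\end{equation}
where $q$ runs over the singular points. For each $q$, fix a resolution as in \ref{setup}, with divisors $E_q$ and $Z_q$.

\begin{lem}\label{onto}
For every singular point $p$, the map $\ob$ sends $K(Z_p)\oplus\bigoplus_{q\ne p}K(E_q)$ onto $H^2(W,\T_W)$.
\end{lem}

\begin{proof}
The local resolutions define a resolution $\pi_0\colon Y_0\to W$. Put
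\[
E_0=\sum_qE_q,\qquad Z_0=Z_p+\sum_{q\ne p}E_q,\qquad\cG_0=\Omega^2_{Y_0}(\log E_0)(\pi_0^*A-Z_0).
\]
The subspace in the statement is the image of $H^0(R^1\pi_{0*}\cG_0)$.

Let $\mathfrak b\subset\m_p$ be the base ideal of $H^0(W,\m_p(A))$. This space maps onto $H^0(S,A|_S)$, because $H^1(\Oh_W)=0$ and $p\notin S$. By \cite{SD}, the base scheme of an ample complete linear system on a K3 surface is empty or a smooth rational curve $\Gamma$. So $\mathfrak b\Oh_S$ is $\Oh_S$ or $\Oh_S(-\Gamma)$.

Let $F$ be the divisorial part of the scheme defined by $\mathfrak b$. Every component of $F$ meets the ample divisor $S$. Hence, if $F\ne0$, then $F|_S=\Gamma$ and $F$ is a prime divisor. In that case, near $S$, the divisor $F$ is smooth and $\mathfrak b=\Oh_W(-F)$.

Blow up further, by $\mu\colon Y\to Y_0$, so that $\pi=\pi_0\mu$ is a log resolution of $\mathfrak b$. If $F\ne0$, choose $\mu$ to be an isomorphism near $S$. Let $E$ be the reduced exceptional divisor of $\pi$. Write $\mathfrak b\Oh_Y=\Oh_Y(-\widetilde F-Z')$, with $\widetilde F$ the strict transform of $F$ and $Z'$ exceptional. Put
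\[
Z''=\max(Z',E),\qquad\cG=\Omega^2_Y(\log E)(\pi^*A-Z''),
\]
the maximum being taken coefficient by coefficient.

We first show that $H^2(Y,\cG)=0$. Let $B$ be effective and exceptional with $-B$ $\pi$-ample. The divisor $\pi^*A-\widetilde F-Z'$ is free. So for $0<\epsilon'\ll\epsilon\ll1$, the $\Q$-divisor
\[
M=\pi^*A-(1-\epsilon)(\widetilde F+Z')-\epsilon'B
\]
is ample. By \eqref{AN} with $\Delta=E+\widetilde F$,
\[
H^2\big(Y,\Omega^2_Y(\log(E+\widetilde F))(\pi^*A-\widetilde F-Z'')\big)=0.
\]
If $F=0$, this is the claim. Otherwise this sheaf is a subsheaf of $\cG$ with quotient $\omega_{\widetilde F}(E+\pi^*A-Z'')$. The $H^2$ of the quotient is dual to $H^0(\widetilde F,Z''-E-\pi^*A)$. That group vanishes, because $\pi^*A$ is nef and, $E$ being disjoint from $S$,
\[
(Z''-E-\pi^*A)\cdot\pi^*A\cdot\widetilde F=-A^2\cdot F<0.
\]

By the Leray spectral sequence, $d_2\colon H^0(R^1\pi_*\cG)\to H^2(W,\pi_*\cG)$ is surjective. The inclusion $\pi_*\cG\subset\T_W$ has cokernel supported on $\pi(E)$, which has dimension at most $1$. Thus the composite
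\begin{equation}\label{d2}
H^0(R^1\pi_*\cG)\to H^2(W,\pi_*\cG)\to H^2(W,\T_W)
\end{equation}
is surjective.

Finally we compare $\cG$ with $\cG_0$. Let $E'=\mu^{-1}(E_0)_{\rm red}$. Since $Z''\ge E$ and $Z''\ge\mu^*Z_p$, we have
\[
\cG\subset\Omega^2_Y(\log E')(-E')\otimes\mu^*\Oh_{Y_0}(\pi_0^*A-Z_0+E_0).
\]
The Grothendieck dual of the pull-back $\Omega^1_{Y_0}(\log E_0)\to R\mu_*\Omega^1_Y(\log E')$ is a map
\[
R\mu_*\Omega^2_Y(\log E')(-E')\to\Omega^2_{Y_0}(\log E_0)(-E_0),
\]
which is the identity where $\mu$ is an isomorphism. We obtain maps $R\pi_*\cG\to R\pi_{0*}\cG_0\to Rj_*\T_{W^\circ}$, which induce the natural inclusions in degree $0$. By functoriality of $d_2$, the surjection \eqref{d2} factors as
\[
H^0(R^1\pi_*\cG)\to H^0(R^1\pi_{0*}\cG_0)\to\bigoplus_qT^1_{W,q}\xrightarrow{\ \ob\ }H^2(W,\T_W).\qedhere
\]
\end{proof}

\sub{Equations of the Hilbert scheme.}\label{hilb}
Embed $W$ in a projective space $\PP$ by a large multiple of $A$. The Euler sequence gives $H^1(W,\T_\PP|_W)=0$, so infinitesimal deformations of $W$ can be embedded in $\PP$, extending any given embedding.

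Let $O$ be the completed local ring of the Hilbert scheme at $[W]$. Let $\Lambda$ be the completed tensor product of the miniversal base rings of the singular points. Choose a map $\Lambda\to O$ which induces the deformations of the singularities in the universal family, and denote its tangent map by
\[
\rho\colon H^0(W,N_{W/\PP})\to\bigoplus_qT^1_{W,q}.
\]
By \eqref{lg}, the image of $\rho$ is the kernel of $\ob$. Put $a=\dim\ker\rho$ and $h=h^2(W,\T_W)$. The following is a standard obstruction argument.

\begin{lem}\label{equations}
As a $\Lambda$-algebra, $O$ is the quotient of $\Lambda[[u_1,\dots,u_a]]$ by an ideal generated by at most $h$ elements.
\end{lem}

\begin{proof}
Write $O=Q/I$, with $Q=\Lambda[[u_1,\dots,u_a]]$ and $I\subset\m_\Lambda Q+(u)^2$. Let $\m=\m_Q$. For $m\gg0$, the kernel of
\[
Q_1=Q/(\m I+\m^m)\to Q_0=Q/(I+\m^m)
\]
is $I/\m I$. Over $Q_0$ we have a deformation of $W$, and $\Lambda\to Q_1$ lifts the deformations of its singular points. The obstruction to gluing these to a lifting of the global deformation lies in $H^2(W,\T_W)\otimes I/\m I$. It vanishes over a quotient $Q_2$ of $Q_1$ by $h$ elements of $I$.

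Embedding the resulting deformation in $\PP$ gives a map $O\to Q_2$ which lifts $O\to Q_0$. This is a map of $\Lambda$-algebras: the two maps $\Lambda\to Q_2$ induce isomorphic liftings of the same deformation over $Q_0$, so they agree by miniversality.

Now $Q\to O\to Q_2$ and the projection $Q\to Q_2$ are $\Lambda$-algebra maps which agree modulo an ideal killed by $\m$. Hence they agree on $\m_\Lambda Q+(u)^2$, and $I$ maps to zero in $Q_2$. So the $h$ chosen elements span $I/\m I$.
\end{proof}

\sub{Proof of Theorem \ref{fano}.}
One implication is clear. For the other, let $W_0$ be a complex Fano 3-fold as in the theorem, all of whose singular points are smoothable. Embed it as in \ref{hilb}, and let $\cH$ be the Hilbert scheme.

Call a point $\eta$ of the scheme $\cH$ \emph{good} if its closure contains $[W_0]$ and all singular points of its geometric fibre are smoothable. The point $[W_0]$ is good. Choose a good point $\eta$ whose closure has the largest possible dimension $n$. Let $k$ be an algebraic closure of its residue field, and let $W$ be the fibre over $k$. The hypotheses of the theorem and the vanishing of $H^1(\T_\PP|_W)$ are open conditions, so they hold for $W$. It suffices to prove that $W$ is smooth.

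Suppose that $W$ has a singular point $p$. For each singular point $q$, choose a smoothing component $\Sigma_q$, and a smoothing given by a smooth curve mapping to $\Sigma_q$. Let $T'_q\subsetneq T_q$ be the subspaces in Proposition \ref{local}, and use the resolutions it provides.

We have $\dim T_q\le\dim\Sigma_q$ (compare \cite{GL}). Indeed, by versality every element of $\TT$ is induced by a derivation from the base ring to $k[[t]]$. By openness of versality, the base is smooth at a general point of the curve. So these derivations form a free $k[[t]]$-module of rank $\dim\Sigma_q$.

Put $N=T_p'\oplus\bigoplus_{q\ne p}T_q$. By Proposition \ref{local}(a),(b) and Lemma \ref{onto}, the map $\ob$ is surjective on $N$. Hence $\rho^{-1}(N)$ has dimension $a+\dim N-h$.

The space $\Der_\C(k)$ has dimension $n$, and it embeds in the tangent space of $\cH_k$ at $[W]$. The map $\rho$ sends a derivation $\partial$ to the classes $\ks(\partial)$ at the singular points. By Proposition \ref{local}(c), we get $\Der_\C(k)\subset\rho^{-1}(N)$. Therefore
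\[
n\ \le\ a-h+\dim N\ <\ a-h+\sum_q\dim\Sigma_q.
\]

Let $\Sigma\subset\Spec O$ be the preimage of $\prod_q\Sigma_q$. By Lemma \ref{equations},
\[
\dim\Sigma\ \ge\ a-h+\sum_q\dim\Sigma_q\ >\ n.
\]
On the other hand, the preimage in $\Spec O$ of the closure of $\eta$ has dimension $n$. So some point of $\Sigma$ maps to a point $\eta'\ne\eta$ of $\cH$ whose closure contains $\eta$.

The relative singular locus of the universal family is finite over $\Spec O$. The completion of the family along this locus is the pull-back of the miniversal deformations of the points $q$. Thus every singularity of a geometric fibre over $\Sigma$ is formally isomorphic to a singularity of a geometric fibre over some $\Sigma_q$, and so it is smoothable. Hence $\eta'$ is good, which contradicts the maximality of $n$. \qed

\end{document}
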